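# Asymptotically Conical $G_2$-Instantons on $\mathbb R^7$ with Structure Group $\mathrm{SU}(2)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct infinitely many smooth, irreducible, asymptotically conical $G_2$-instantons on $\mathbb R^7$ with structure group $\mathrm{SU}(2)$. Their limits at infinity are irreducible $\mathrm{SU}(2)$-instantons on the nearly Kähler six-sphere, of arbitrarily large energy. As an application, we show that $G_2$-instantons with structure group $\mathrm{SU}(2)$ can have isolated conical singularities of infinitely many types, each of which arises as a limit of smooth instantons. The connections are invariant under a circle acting on the bundle with large weight. They are obtained by gluing BPS monopoles along the four-manifold swept out by a Harvey–Lawson associative submanifold.

**Contents.** 1 Introduction. 2 Preliminaries. 3 A Circle of Associative Submanifolds. 4 The Approximate Solution. 5 Analysis of the Twisted Dirac Operator. 6 Construction of the Instantons. 7 An Application to Singularities.

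## 1 Introduction

A $G_2$-instanton is a connection whose curvature is annihilated by the 4-form of a $G_2$-structure. Donaldson–Thomas [6] and Donaldson–Segal [5] proposed counting these connections on compact manifolds, and the chief obstacle is that the moduli space need not be compact. By the work of Tian [20], a sequence of instantons can lose energy along an associative submanifold, and its limit can have non-removable singularities. The simplest singularity is an isolated conical point. It is modelled on an instanton over the nearly Kähler $S^6$, and its formation is modelled on an asymptotically conical (AC) instanton over $\mathbb R^7$. One would therefore like to know which such models exist.

The basic example is the instanton of Günaydin–Nicolai [9]. It has structure group $G_2$ and converges to the canonical connection of $S^6=G_2/\mathrm{SU}(3)$; see also Harland et al. [11]. Charbonneau–Harland [4] proved that this limit is rigid. Driscoll [7] developed the deformation theory of AC instantons and showed that the Günaydin–Nicolai instanton is the only unobstructed one with this limit. Conically singular instantons are studied by Wang [23] and, in dimension six, by Gutwein–Wang [10].

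The models on $\mathbb R^7$ that we know of in the literature all have homogeneous limits, and a non-flat homogeneous connection on $S^6$ needs a structure group containing a quotient of $\mathrm{SU}(3)$. There are $\mathrm{SU}(2)$-instantons on other AC $G_2$-manifolds [15], but these do not describe singularities over a smooth base. For $\mathrm{SU}(2)$, the first case of the counting problem, it appears to have been unknown whether there is any non-flat instanton on $S^6$, or any non-flat AC instanton on $\mathbb R^7$.

This article shows that there are infinitely many of both. For each large even integer $k$, Theorem 6.4 gives a smooth irreducible AC $\mathrm{SU}(2)$-instanton on $\mathbb R^7$. Its limit $A_{k,\infty}$ is an irreducible instanton on $S^6$ with
$$\int_{S^6}|F_{A_{k,\infty}}|^2=\frac{32\pi^4}{\sqrt3}\,k+O(k^{1/2}).$$

The construction starts from Atiyah's observation [1] that a circle-invariant instanton in dimension four is a monopole, whose mass is the weight of the action on the bundle. A large weight supplies the small parameter which the scale-invariant problem otherwise lacks. We move an associative submanifold around by a circle in $G_2$, and glue a monopole into each normal space of the resulting four-manifold.

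The use of the deformation operator of an associative to control the approximate kernel follows Walpuski [22], who glued four-dimensional instantons along compact associatives. Concentration of monopoles in codimension three was proposed in [5] and analysed by Li [13]. Related gluing constructions have been carried out for calorons by Foscolo–Ross [8], and for the second order Yang–Mills–Higgs equations by Badran [3].

Section 2 collects the results we quote. Section 3 describes the four-manifold, and Section 4 builds an approximate solution along it. In Section 5 we invert the linearised equation with bounds independent of $k$. Section 6 solves the non-linear equation and proves convergence at infinity, and Section 7 draws the consequences for singularities.

## 2 Preliminaries

### 2.1 $G_2$-Instantons and the Dirac Operator

Write points of $\mathbb R^7=\mathbb R\oplus\mathbb C^3$ as $p=(x_0,z_1,z_2,z_3)$. Let $\varphi=dx_0\wedge\omega+\operatorname{Re}\Omega$ and $\psi=*\varphi$, where $\omega$ and $\Omega$ are the standard forms on $\mathbb C^3$. A connection $A$ is a $G_2$-instanton if $\psi\wedge F_A=0$, and it is then Yang–Mills.

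We identify $\mathfrak{su}(2)=\mathfrak{so}(3)$ with $(\mathbb R^3,\times)$, so that $|\xi|^2=-2\operatorname{tr}\xi^2$. It suffices to construct $\mathrm{SO}(3)$-connections, since on $\mathbb R^7$ these lift to $\mathrm{SU}(2)$.

A spinor is a section $u=(f,a)$ of $(\Lambda^0\oplus\Lambda^1)\otimes\operatorname{Ad}P$. For any connection $A$ the twisted Dirac operator is
$$D_A(f,a)=\big(d_A^*a,\ d_Af+*(\psi\wedge d_Aa)\big)=\sum_i\gamma(e_i)\nabla_iu,$$
where $\gamma$ is Clifford multiplication. It is formally self-adjoint, and
$$D_A^2=\nabla^*\nabla+F_A\cdot\ .\tag{2.1}$$
The untwisted operator is denoted $D$.

### 2.2 Asymptotically Conical Instantons

Let $r=(1+|p|^2)^{1/2}$. We use the terminology of [7].

**Definition 2.1.** A connection $A$ on $\mathbb R^7$ is *AC with rate* $\mu<0$ if there is a connection $A_\infty$, pulled back from $S^6$, such that in some gauge on the end $|\nabla^j(A-A_\infty)|=O(r^{\mu-1-j})$ for all $j\ge0$.

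If $A$ is a $G_2$-instanton then so is the cone $A_\infty$. This says that $A_\infty$ is a nearly Kähler instanton on $S^6$, and such connections are Yang–Mills [24].

**Lemma 2.2.** *Let $A$ be a smooth $G_2$-instanton on $\mathbb R^7$ and put $e(t)=t^{-3}\int_{B_t}|F_A|^2$. Suppose that $|F_A|=O(r^{-2})$ and $e(2t)-e(t)=O(t^{-\delta})$ for some $\delta>0$. Then $A$ is AC, and $\int_{S^6}|F_{A_\infty}|^2=3\lim_{t\to\infty} e(t)$.*

*Proof.* Uhlenbeck's gauge theorem [21] and elliptic regularity give $|\nabla^jF_A|=O(r^{-2-j})$. Let $F_{\rm rad}$ be the contraction of $F_A$ with the unit radial vector. Price's monotonicity formula [18] states that $e(2t)-e(t)$ is a fixed positive multiple of $\int_{B_{2t}\setminus B_t}|p|^{-3}|F_{\rm rad}|^2$. By interpolation, $|\nabla^jF_{\rm rad}|=O(r^{-2-j-\delta/4})$ for every $j$.

In radial gauge, $A$ is a path of connections on $S^6$ whose derivative in $\log|p|$ is $|p|F_{\rm rad}$. Integrating, we find by induction on $j$ that the path converges in $C^j$ with rate $-\delta/4$. The energy formula follows. ∎

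We shall use the norm and pairing
$$\|u\|^2=\int_{\mathbb R^7}|u|^2r^{-3},\qquad (u,u')=\int_{\mathbb R^7}\langle u,u'\rangle r^{-4},$$
so that $|(u,u')|\le\|u/r\|\,\|u'\|$. The Lockhart–McOwen theory [14] shows that $D$ is an isomorphism of weighted Sobolev spaces at all rates in $(-6,0)$. The rates $-1$ and $-5$ give the following.

**Lemma 2.3.** *If $\|g\|<\infty$, then each of the equations $D\phi=g$ and $D(r^{-4}\phi)=r^{-4}g$ has a unique solution with $\|\nabla\phi\|+\|\phi/r\|\le C\|g\|$.*

### 2.3 The BPS Monopole

For $s\in\mathbb R^3$ put $\hat s=s/|s|$ and $\langle s\rangle=(1+|s|^2)^{1/2}$. The monopole of Prasad–Sommerfield [17] is the connection
$$\mathbb A=-\Big(1-\frac{|s|}{\sinh|s|}\Big)\hat s\times d\hat s+\Phi\,ds_4,\qquad \Phi=\Big(\coth|s|-\frac1{|s|}\Big)\hat s,$$
on $\mathbb R^4=\{(s,s_4)\}$. We orient $\mathbb R^4$ so that its curvature $\mathbb F$ is anti-self-dual. Then $|\mathbb F|=O(\langle s\rangle^{-2})$ and $\int_{\mathbb R^3}|\mathbb F|^2=8\pi$.

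Up to exponentially small terms, $\mathbb A$ equals the Dirac monopole
$$\mathbb A^{\rm D}=-\hat s\times d\hat s+(1-|s|^{-1})\hat s\,ds_4,$$
for which $\hat s$ is parallel. Both connections are invariant under $(s_3,s_4)\mapsto(-s_3,-s_4)$ combined with the gauge rotation $\jmath=\operatorname{diag}(-1,-1,1)$.

Identify $\mathbb R^4$ with a coassociative plane in $\mathbb R^7$, in such a way that anti-self-dual forms annihilate $\psi$. Let $\nu_1,\dots,\nu_4$ be its coordinate frame, and $e_1,e_2,e_3$ an orthonormal frame of its orthogonal complement. On spinors depending only on $s$, the Dirac operator is
$$D_{\mathbb A}=\sum_{a=1}^3\gamma(\nu_a)\nabla_a+\gamma(\nu_4)\,\Phi\times .$$

Its $L^2(\mathbb R^3)$-kernel consists exactly of the 1-forms $\xi(n)=\iota_n\mathbb F$ with $n\in\mathbb R^4$. Indeed, on the components along $1,e_1,e_2,e_3$ the curvature term in (2.1) vanishes. On the remaining components $D_{\mathbb A}$ is the gauge-fixed linearised Bogomolny operator, whose $L^2$-kernel in charge one is four-dimensional [19, 2].

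Define $\pi w=\sum_{a=1}^4\big(\int\chi_0\langle w,\xi(\nu_a)\rangle\,ds\big)\nu_a$, where $\chi_0\geq0$ is a smooth radial function supported in $\{|s|<1\}$. Since $\langle\xi(n),\xi(n')\rangle=\frac12|\mathbb F|^2\langle n,n'\rangle$, we can normalise $\chi_0$ so that $\pi\xi(n)=n$.

**Lemma 2.4.** *If $w$ is compactly supported and $\pi w=0$, then*
$$\int_{\mathbb R^3}|\nabla w|^2+|\Phi\times w|^2+\langle s\rangle^{-2}|w|^2\le C\int_{\mathbb R^3}|D_{\mathbb A}w|^2 .$$

*Proof.* By the Kato and Hardy inequalities the first term controls the third. Complete in the norm on the left. The curvature term in (2.1) contributes at most $C\int\langle s\rangle^{-2}|\Phi\times w|^2+e^{-|s|/2}|w|^2$, which is compact for this norm. So if the estimate fails, there is a non-zero $w$ in the completion with $D_{\mathbb A}w=0$ and $\pi w=0$.

The part of $w$ orthogonal to $\Phi$ is in $L^2$. Outside a ball, $\langle w,\hat s\rangle$ lies in $L^6$ and solves the untwisted Dirac equation with exponentially decaying source, so it is $O(|s|^{-2})$. Thus $w\in L^2$ and $w=\xi(n)$. But then $n=\pi w=0$. ∎

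## 3 A Circle of Associative Submanifolds

### 3.1 The Harvey–Lawson Submanifold

Harvey–Lawson [12] showed that
$$Q=\{x_0=0,\ \ |z_1|^2-1=|z_2|^2=|z_3|^2,\ \ z_1z_2z_3\in[0,\infty)\}\cong S^1\times\mathbb R^2$$
is special Lagrangian in $\mathbb C^3$, and hence associative. It converges, with displacement $O(r^{-1})$, to the cone $C$ over the flat torus
$$\Sigma=\{|z_j|^2=\tfrac13,\ z_1z_2z_3>0\}.$$
This torus has area $4\pi^2/\sqrt3$.

Let $\mathrm{SU}(2)\subset G_2$ act on $(z_1,z_2)$. Let $\tau_\theta\in\mathrm{SU}(2)$ be the real rotation through the angle $\theta$, and let $X$ be its generating vector field. The group
$$H=\{\operatorname{diag}(a,b,c)\in\mathrm{SU}(3)\ ;\ b=\pm a\}$$
preserves $Q$ and contains $\tau_\pi$. An element of $H$ conjugates $\tau_\theta$ to $\tau_{\pm\theta}$ according to the sign $\operatorname{sgn}=b/a$. Let $\Gamma$ be the group generated by $H$ and the $\tau_\theta$, with $\operatorname{sgn}(\tau_\theta)=1$. Its identity component is a 2-torus.

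**Lemma 3.1.** *The set $M=\bigcup_\theta\tau_\theta Q$ is an embedded four-manifold, and $\tau_\theta q\mapsto\theta$ is a submersion $M\to\mathbb R/\pi\mathbb Z$. Moreover $M$ is the transverse zero set of a map $(g_1,g_2,g_3)\colon\mathbb R^7\to\mathbb R^3$, where $g_1,g_2$ are $\Gamma$-invariant and $g_3$ transforms by $\operatorname{sgn}$. This map converges, with relative error $O(r^{-2})$, to a map homogeneous of degree one which has the same properties for $C$ on $\mathbb R^7\setminus\{0\}$.*

*Proof.* Put
$$h=(|z_1|^2-|z_2|^2,\ 2\operatorname{Re}z_1\bar z_2,\ 2\operatorname{Im}z_1\bar z_2),\qquad w=(2z_1z_2,\ z_2^2-z_1^2,\ i(z_1^2+z_2^2)),$$
$$V=h+2\sqrt{(1+r^2)/3}\ \operatorname{Re}(z_3w).$$
On both $h$ and $w$, the element $\tau_\theta$ acts as rotation through $2\theta$ about the third axis, and $\operatorname{diag}(e^{i\theta},e^{-i\theta},1)$ acts as rotation through $2\theta$ about the first. Hence $V$ is $\mathrm{SU}(2)$-equivariant. It is also invariant under $\operatorname{diag}(a,a,a^{-2})$.

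At the point $z=(\sqrt{1+t^2},t,t)$ of $Q$ one finds $V=((1+2t^2)^2,0,0)$. These points meet every orbit of the diagonal torus in $Q$, so $V/|V|=(1,0,0)$ on $Q$.

Let $W=\{x_0=0,\ |z_1|^2+|z_2|^2-2|z_3|^2=1\}$. The group $\mathrm{SU}(2)$ acts simply transitively on each slice $z_3=\text{const}$ of $W$, and $Q$ meets each slice in one orbit of the diagonal circle. So $V/|V|\colon W\to S^2$ is an equivariant submersion with fibre $Q$. The set $M$ is the preimage of the equator, and $2\theta$ is the longitude. We take
$$g_1=\pm x_0,\qquad g_2=(|z_1|^2+|z_2|^2-2|z_3|^2-1)/r,\qquad g_3=V_3/r^3 .$$
The element $\operatorname{diag}(i,-i,1)$ reverses the sign of $V_3$, which gives the equivariance. Keeping only the terms of top degree, we have $V=(4t^4,0,0)$ at $z=(t,t,t)$, so the same argument applies to $C$. ∎

Let $R=|d\theta|^{-1}$ on $M$. By the lemma $R$ is comparable to $r$. Let $\nu_1,\nu_2,\nu_3$ be the Gram–Schmidt orthonormalisation of $\nabla g_1,\nabla g_2,\nabla g_3$ along $M$, and let $\nu_4=R\nabla\theta$.

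These four vectors frame the coassociative normal space of each leaf $\tau_\theta Q$. We choose the sign of $g_1$ so that they have the orientation of Section 2.3. They then extend uniquely to a frame $(e_i,\nu_a)$ which is $G_2$-equivalent to the one used there. This frame is invariant under $\tau_\theta$, and the $e_i$ are tangent to the leaves.

### 3.2 The Deformation Operator of $Q$

McLean's operator [16] on the normal bundle of $Q$ is the formally self-adjoint operator
$$\mathcal Jn=\sum_i e_i\times\nabla_{e_i}^\perp n .$$
We use the norms $\|n\|_Q^2=\int_Q|n|^2r^{-3}$ and $\|n\|_1=\|\nabla n\|_Q+\|n/r\|_Q$.

**Lemma 3.2.** *There are constants $C,r_0$ such that the following hold for every $H$-invariant $g$ with $\|g\|_Q<\infty$.*

1. *There is an $H$-invariant $n$ with $\mathcal Jn=g$ and $\|n\|_1\le C\|g\|_Q$.*
2. *There is an $H$-invariant $m$ with $\mathcal J(r^{-4}m)=r^{-4}g$ on $\{r\ge r_0\}$ and $\|m\|_1\le C\|g\|_Q$.*

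*Proof.* Write $n=f\partial_0+J\beta^\sharp$, where $f$ is a function and $\beta$ is a 1-form on $Q$. For tangent vectors $u,v$ we have $u\times\partial_0=-Ju$ and $u\times Jv=\langle u,v\rangle\partial_0-J(u\times v)$. Hence
$$\mathcal J(f,\beta)=-(d^*\beta,\ df+*d\beta).$$

We apply the theory of [14] to $H$-invariant sections, at the dual rates $1$ and $-3$. The operator is Fredholm at a given rate if the cone has no invariant homogeneous solution of that rate. (The critical rates are real, by self-adjointness.)

The $H$-invariant characters of $\Sigma$ are the powers $(z_1/z_2)^{2j}$, with Laplace eigenvalues $24j^2$. In particular $2$ and $6$ do not occur, so $C$ has no invariant homogeneous harmonic function of degree $1$, $2$, $-2$ or $-3$. For a homogeneous solution of rate $1$ or $-3$, the function $f$ is harmonic and therefore zero. Then $\beta$ is closed and coclosed, so it is the differential of a homogeneous harmonic function of degree $2$ or $-2$, and it vanishes too.

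The cokernel at rate $1$ is the kernel at rate $-3$. For an element of this kernel, $f=0$ by the maximum principle. The closed form $\beta=O(r^{-3})$ has no period, as one sees by moving the generating loop to infinity. Its primitive is harmonic and tends to a constant on the single end, so $\beta=0$. This proves (1).

At rate $-3$ the range is closed and of finite codimension. It therefore has a complement spanned by compactly supported sections, which proves (2). ∎

## 4 The Approximate Solution

From now on $k$ is a large even integer and $\varepsilon=1/k$. The symbols $\lesssim$, $\asymp$ and $O(\cdot)$ involve constants independent of $k$, unless we say otherwise. *Invariant* means $\Gamma$-invariant.

### 4.1 Construction

Fix a small $\kappa>0$. For $1\le j\le4$ let $U_j$ be the tubular neighbourhood consisting of the points $y+\sum_{a\le3}x_a\nu_a(y)$ with $y\in M$ and $|x|<j\kappa R(y)$. For $j\le3$ let $\chi_j$ be a cut-off function of $|x|/R$, equal to $1$ on $U_j$ and supported in $U_{j+1}$. Write $\chi=\chi_1$ and put
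$$\lambda=\varepsilon R,\qquad s=x/\lambda,\qquad s_4=k\theta .$$
With $y=\tau_\theta q$, we use $(q,\theta,s)$ as coordinates on the tube.

Let $\rho\asymp\varepsilon r+\operatorname{dist}(\cdot,M)$ be a smooth invariant function with $|\nabla^j\rho|\lesssim\rho^{1-j}$. In the tube $\rho\asymp\lambda\langle s\rangle$, and outside $U_1$ we have $\rho\asymp r$.

The derivative of $(g_1,g_2,g_3)$ in $x$ along $M$ is triangular with positive diagonal. So for small $\kappa$ the vector $\chi_3x+(1-\chi_3)(g_1,g_2,g_3)$ vanishes only on $M$. Normalising it gives a map $\Theta_0\colon\mathbb R^7\setminus M\to S^2$ which equals $\hat s$ on $U_3\setminus M$.

We define a bundle $\operatorname{Ad}P$ from two trivial $\mathbb R^3$-bundles, an *inner* one over $U_3$ and an *outer* one over $\mathbb R^7\setminus M$. The transition function from inner to outer is $\exp(k\theta\,\hat s\times)$, which is well defined since $k$ is even.

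An element of $H$ acts on the fibres of both pieces by $1$ or $\jmath$, according to its sign. The element $\tau_\theta$ acts trivially on the inner fibres and by $\exp(k\theta\,\Theta_0\times)$ on the outer fibres. These actions agree on the overlap and define an action of $\Gamma$, under which $\Theta_0$ transforms by $\operatorname{sgn}$.

On the outer bundle consider the connection
$$A^{\rm out}=-\Theta_0\times d\Theta_0-\chi_2\frac R{|x|}\Theta_0\,d\theta .$$
It does not depend on $k$, and $\Theta_0$ is parallel for it. On $U_2\setminus M$, in the inner trivialisation, it is the pullback of $\mathbb A^{\rm D}$ by the map $(s,s_4)$. Therefore
$$A=A^{\rm out}+\chi_2\,(s,s_4)^*(\mathbb A-\mathbb A^{\rm D})$$
is a smooth invariant connection on $\mathbb R^7$, equal to $(s,s_4)^*\mathbb A$ on $U_2$. Its error is
$$E_A=*(\psi\wedge F_A).$$

Let $\Theta$ be $\Theta_0$ multiplied by a cut-off function of $|s|$, which vanishes for $|s|\le1$ and equals $1$ for $|s|\ge2$. For a spinor $v$ put
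$$v^\parallel=\langle v,\Theta\rangle,\qquad v^\perp=v-v^\parallel\Theta .$$

Let $u$ be a $\tau_\theta$-invariant spinor or tensor. On $U_2$ we write $\hat u(q,s)$ for its components in the frame $(e_i,\nu_a)$ at $y$ and in the inner trivialisation. Let $\partial_i$ be differentiation in $q$ along $e_i$ with $s$ fixed, and let $T_i$ be the operator $\hat u\mapsto\chi R\,\partial_i\hat u$. We define
$$|u|_N=\sum_{|I|+j\le N}\rho^j|\nabla^jT^Iu| .$$

**Lemma 4.1.** *For each $N$ the following hold.*

1. *$|F_A|_N\lesssim\rho^{-2}$ and $|E_A|_N\lesssim(r\rho)^{-1}$.*
2. *$|\Theta|_N\lesssim1$. Also $\nabla\Theta$ is supported in $U_3$, and $|\nabla\Theta|\lesssim\lambda^{-1}e^{-|s|/2}$.*
3. *If $v$ is $\tau_\theta$-invariant, then $|v^\perp|_N\lesssim\varepsilon r\,(|\nabla v|_N+|v/\rho|_N)$.*
4. *If $u$ is $\tau_\theta$-invariant and $c_i=\langle X,e_i\rangle/R$, then on $U_2$*
$$D_Au=\lambda^{-1}D_{\mathbb A}\hat u+\sum_i\gamma(e_i-c_i\nu_4)\,\partial_i\hat u+O\Big(\frac\rho r|\nabla u|+\frac{|u|}r\Big).\tag{4.1}$$

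*Proof.* Along $M$ the coordinate vector fields are $e_i$, $X=R(\nu_4+\sum c_ie_i)$ and $\lambda\nu_a$. The dual coframe is
$$e_i-c_i\nu_4,\qquad d\theta=\nu_4/R,\qquad ds_a=\nu_a/\lambda .$$
Away from $M$ these formulae acquire relative errors $O(|x|/R)$. The errors are smooth functions of $q$ and $x/R$, independent of $k$, with scale-invariant bounds.

Up to derivatives of the frame, the covariant derivatives along the coordinate fields are $\partial_i$, $k\Phi\times$ and the covariant derivatives of $\mathbb A$ in $s$. This gives (4). It also shows that on $U_2$
$$F_A=\lambda^{-2}\big(\mathbb F+O(|x|/R)\,\mathbb F\big).\tag{4.2}$$
The leading term annihilates $\psi$, so $|E_A|\lesssim(|x|/R)\rho^{-2}$. These bounds survive differentiation by $T_i$ and $\rho\nabla$, since $\Phi\times\mathbb F$ and all its derivatives decay exponentially. Outside $U_2$ the connection differs from $A^{\rm out}$ by an exponentially small term. This proves (1) and (2).

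Where $|s|\geq2$, and outside the tube, invariance reads
$$\nabla_Xv+(\nabla X)\cdot v=kb\,\Theta\times v .$$
Here $b=|\Phi|$ on $U_2$ and $b=1+O(\varepsilon)$ elsewhere. Solving for $v^\perp=-\Theta\times(\Theta\times v)$ and differentiating gives (3) in this region. Where $|s|\le2$ we have $\rho\asymp\varepsilon r$, and (3) is immediate. ∎

For the reason given in this proof, the bounds on coefficients in what follows remain true after applying $T_i$ or $\rho\nabla$.

### 4.2 The Approximate Kernel

Let $n$ be a normal vector field on $Q$, invariant under $\tau_\pi$. Extend it to $M$ by the circle action, and then to $\mathbb R^7$ by $\tilde n=\chi\,n(y)$. Put
$$Z(n)=(0,-\iota_{\tilde n}F_A).$$
By (4.2),
$$\widehat{Z(n)}=-\lambda^{-2}\chi\big(\xi(n)+O(\varepsilon\langle s\rangle^{-1})\,n\big).\tag{4.3}$$
Thus every $\tau_\theta$-invariant spinor can be written uniquely as
$$u=Z(n)+v,\qquad \pi\hat v(q,\cdot)=0\ \text{ for all }q\in Q,\tag{4.4}$$
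and $n=n(u)=-\lambda^2(1+O(\varepsilon))\pi\hat u$. If $u$ is invariant, then $n$ is $H$-invariant and $v$ is invariant.

The operator we shall invert is
$$\mathcal L=D_A+K,\qquad Ku=(0,\nabla_{\widetilde{n(u)}}E_A).$$
The term $K$ appears because we shall realise $n$ by a diffeomorphism. Note that $Kv=0$ in (4.4).

The volume form of the tube is $(1+O(|x|/R))\lambda^3R\,ds\,d\theta\,d\mathrm{vol}_Q$. With (4.3) and Lemma 4.1(1) this gives
$$\|Z(n)/r\|\asymp k^{1/2}\|n/r\|_Q,\qquad k^{1/2}\|n(u)/r\|_Q+\|Ku\|\lesssim\|u/r\|.\tag{4.5}$$

**Lemma 4.2.** *The 1-form part of $\mathcal LZ(n)$ is*
$$*(L_{\tilde n}\psi\wedge F_A)+\nabla\tilde n\star E_A,\tag{4.6}$$
*where $L_{\tilde n}$ is the Lie derivative and $\star$ is a constant bilinear map. Moreover, there is a constant $c_0\ne0$ such that*
$$|\mathcal LZ(n)|+|D_AZ(n)|\lesssim(|\nabla n|+|n|/r)\,\rho^{-2},\tag{4.7}$$
$$(Z(m),\mathcal LZ(n))=c_0k\int_Q\langle m,\mathcal Jn\rangle r^{-4}+O(\log k)\,\|m/r\|_Q\|n\|_1 .\tag{4.8}$$

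*Proof.* By the Bianchi identity, $d_A\iota_{\tilde n}F_A$ is the covariant Lie derivative $L^A_{\tilde n}F_A$. We have
$$-\psi\wedge L^A_{\tilde n}F_A=L_{\tilde n}\psi\wedge F_A-L^A_{\tilde n}(\psi\wedge F_A).$$
The last term equals $\nabla_{\tilde n}(\psi\wedge F_A)$ up to a term bilinear in $\nabla\tilde n$ and $E_A$, and $K$ cancels $\nabla_{\tilde n}E_A$. This proves (4.6). The bound (4.7) follows from (4.1), (4.3) and $D_{\mathbb A}\xi(n)=0$.

The first term of (4.6) contributes to (4.8) the integral of
$$-r^{-4}\langle\iota_{\tilde m}F_A\wedge F_A\rangle\wedge L_{\tilde n}\psi=-\tfrac12r^{-4}\,\iota_{\tilde m}\langle F_A\wedge F_A\rangle\wedge L_{\tilde n}\psi .$$
Up to relative errors $O(|x|/R)$, we may replace $\langle F_A\wedge F_A\rangle$ by $\pm\lambda^{-4}|\mathbb F|^2\nu_1\wedge\dots\wedge\nu_4$, and evaluate the other factors at $y$.

Since $Q$ is associative, $\psi(\cdot,e_1,e_2,e_3)=0$. It follows that $(L_{\tilde n}\psi)(m,e_1,e_2,e_3)=\pm\langle m,\mathcal Jn\rangle$. Integration in $s$ and $\theta$ now gives the main term, with $|c_0|=4\pi^2$.

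The relative errors, and the second term of (4.6), replace the factor $k\int\langle s\rangle^{-4}ds$ by $\int_{|s|\lesssim k}\langle s\rangle^{-3}ds=O(\log k)$. ∎

We record two further inequalities. The first follows from $\int\rho^{-2}dx\lesssim r$ on each fibre, and the second is Hardy's inequality in codimension three:
$$\big\|(|\nabla n|+|n|/r)/(r\rho)\big\|_{U_2}\lesssim\|n\|_1,\qquad \|\phi/\rho\|\lesssim\|\nabla\phi\|+\|\phi/r\| .\tag{4.9}$$

## 5 Analysis of the Twisted Dirac Operator

### 5.1 A Uniform Elliptic Estimate

For a $\tau_\theta$-invariant spinor define
$$[u]=\|u/r\|+\|(\rho/r)\nabla u\|+\|\partial(\chi\hat u)\|+\|\lambda^{-1}D_{\mathbb A}(\chi\hat u)\| .$$

**Proposition 5.1.** *Let $u=Z(n)+v$ be compactly supported and $\tau_\theta$-invariant, decomposed as in (4.4). Then*
$$[u]\lesssim\|D_Au\|+\|u/r\|,\tag{5.1}$$
$$k^{1/2}\|n\|_1+\|\nabla v\|+\|v/\rho\|\lesssim[u],\tag{5.2}$$
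$$\|u/r\|\lesssim k^{1/2}\|n/r\|_Q+\|v^\parallel/r\|+\varepsilon[u].\tag{5.3}$$

*Proof.* Pair (2.1) with $(\rho/r)^2r^{-3}u$ and integrate. Since $|F_A|\lesssim\rho^{-2}$ and $|\nabla\rho|\lesssim1$, we obtain
$$\|(\rho/r)\nabla u\|\lesssim\|D_Au\|+\|u/r\| .$$
Let $\mathcal P$ be the sum of the two explicit terms in (4.1). It follows that $\|\mathcal P(\chi\hat u)\|\lesssim\|D_Au\|+\|u/r\|$.

Suppose first that $q$ ranges over $\mathbb R^3$ and that $\lambda$ and the $c_i$ are constant. Then $\mathcal P=\mathcal P_1+\mathcal P_2$, where
$$\mathcal P_1=\lambda^{-1}D_{\mathbb A}-\gamma(\nu_4)\sum c_i\partial_i,\qquad \mathcal P_2=\sum\gamma(e_i)\partial_i .$$
These operators are symmetric and anticommute. So in $L^2(dq\,ds)$ we have
$$|\mathcal Pw|_{L^2}^2=|\mathcal P_1w|_{L^2}^2+|\partial w|_{L^2}^2 .$$
As the $c_i$ are bounded, $\mathcal Pw$ controls both $\partial w$ and $\lambda^{-1}D_{\mathbb A}w$.

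In general, cover $Q$ by balls of radius $\delta r$ with bounded overlap, and freeze the coefficients on each ball. This changes $\mathcal Pw$ by $O(\delta)(|\partial w|+|\lambda^{-1}D_{\mathbb A}w|)$, which can be absorbed for a small fixed $\delta$. A partition of unity in $q$ produces errors $O(|u|/r)$. This proves (5.1).

Differentiating $n=-\lambda^2(1+O(\varepsilon))\pi\hat u$ gives $k^{1/2}\|n\|_1\lesssim[u]$. By (4.3) we have $[Z(n)]\lesssim k^{1/2}\|n\|_1$, and hence $[v]\lesssim[u]$. Lemma 2.4, applied to $\chi\hat v$ on each fibre, now bounds $v/\rho$ and the derivatives of $v$ in $s$ and $\theta$ on $U_1$. The derivatives in $q$ are bounded by $[v]$, and outside $U_1$ we have $\rho\asymp r$. This proves (5.2).

Finally, (5.3) follows from (4.5), (5.2) and Lemma 4.1(3). ∎

### 5.2 Solvability

**Proposition 5.2.** *There are constants $r_1$ and $\mu_0\in(0,1)$ such that the following hold for large $k$.*

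1. *For each invariant $E$ with $\|E\|<\infty$ there is an invariant $u$, depending linearly on $E$, with $\mathcal Lu=E$ and $\|u/r\|\lesssim\|E\|$.*
2. *If $u$ is invariant and has compact support in $\{r\ge r_1\}$, then $\|u/r\|\lesssim\|\mathcal Lu\|$.*

*Both statements remain true with $\|\cdot\|$ replaced by $\|\varpi\cdot\|$, uniformly over positive functions $\varpi(r)$ with $|\nabla\log\varpi|\le\mu_0/r$.*

*Proof.* (1) Let $w=Z(m)+v$ be smooth, invariant and compactly supported. Let $h=\mathcal L^\dagger w$, where the adjoint is taken for the pairing $(\cdot,\cdot)$. By the Riesz representation theorem it suffices to prove
$$\|w/r\|\lesssim\|h\| .$$
By (4.5) we have $\|h-D_Aw\|\lesssim\|w/r\|$. So (5.1) gives $[w]\lesssim\|h\|+\|w/r\|$.

We first estimate $m$. By Lemma 3.2(1), choose $n$ with $\mathcal Jn=m/r$ and $\|n\|_1\lesssim\|m/r\|_Q$. In the identity
$$(Z(m),\mathcal LZ(n))=(h,Z(n))-(v,\mathcal LZ(n))$$
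the left side is $(c_0k+O(\log k))\|m/r\|_Q^2$, by (4.8). By (4.5), (4.7) and (4.9), the right side is $O(k^{1/2}\|h\|+\|v/\rho\|)\,\|m/r\|_Q$. Therefore
$$k^{1/2}\|m/r\|_Q\lesssim\|h\|+\varepsilon^{1/2}[w].\tag{5.4}$$

Next we estimate $v^\parallel$. By Lemma 2.3, solve $D\phi=v^\parallel/r$. By uniqueness $\phi$ transforms by $\operatorname{sgn}$, so $\Theta\phi$ is invariant. Since $\Theta=0$ on $\{|s|\le1\}$ we have $n(\Theta\phi)=0$, and so
$$\mathcal L(\Theta\phi)=\Theta\,v^\parallel/r+\gamma(\nabla\Theta)\phi .$$
Pair this with $w$. The left side gives $(h,\Theta\phi)$, and the first term on the right gives $\|v^\parallel/r\|^2$ when paired with $v$. Lemma 4.1(2) shows that
$$|(v,\gamma(\nabla\Theta)\phi)|\lesssim\varepsilon\|v/\rho\|\,\|\phi/\rho\|,\qquad \|\gamma(\nabla\Theta)\phi\|\lesssim\|\phi/\rho\| .\tag{5.5}$$
Also $\|\phi/\rho\|\lesssim\|v^\parallel/r\|$ by (4.9). Hence
$$\|v^\parallel/r\|\lesssim\|h\|+\|Z(m)/r\|+\varepsilon[w].$$

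Combining this with (5.3) and (5.4) gives
$$\|w/r\|\lesssim\|h\|+\varepsilon^{1/2}[w]\lesssim\|h\|+\varepsilon^{1/2}\|w/r\| .$$
For large $k$ the last term can be absorbed.

(2) Write $u=Z(n)+v$ and $E=\mathcal Lu=\mathcal LZ(n)+D_Av$. Choose $r_1$ so that $n$ is supported in $\{r\ge r_0\}$.

Take $m$ from Lemma 3.2(2) with $g=n/r$, and pair $E$ with $Z(m)$. The main term in (4.8) is $c_0k\|n/r\|_Q^2$. After an integration by parts, (4.7) and (4.9) bound $(Z(m),D_Av)$ by a multiple of $\|m\|_1\|v/\rho\|$. Thus
$$k^{1/2}\|n/r\|_Q\lesssim\|E\|+\varepsilon^{1/2}[u].$$

Now solve $D(r^{-4}\phi)=r^{-5}v^\parallel$ and pair $E$ with $\Theta\phi$. Integration by parts and (5.5) give
$$(\Theta\phi,D_Av)=\|v^\parallel/r\|^2+O(\varepsilon)[u]\,\|\phi/\rho\| .$$
Moreover
$$|(\Theta\phi,\mathcal LZ(n))|\lesssim\|\phi/\rho\|\,\|n\|_1\lesssim\varepsilon^{1/2}[u]\,\|\phi/\rho\| .$$
So $\|v^\parallel/r\|\lesssim\|E\|+\varepsilon^{1/2}[u]$, and we conclude as in (1).

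For the last assertion, note that $\log\varpi$ varies by $O(\mu_0)$ on each fibre of the tube. Hence $\|(\varpi\mathcal L\varpi^{-1}-\mathcal L)u\|\lesssim\mu_0\|u/r\|$. For small $\mu_0$ this perturbation is handled by a Neumann series in (1), and is absorbed in (2). ∎

### 5.3 A Regularity Result

The error $E_A$ does not decay in the scale-invariant sense, so we use norms which are uniform over the regions $\mathcal A_j=\{2^j\le r\le2^{j+1}\}$.

**Definition 5.3.** Fix $N\in\{8,9\}$. For invariant $E$ and $u=Z(n)+v$, put
$$\|E\|_{Y,j}=\big\||E|_N\big\|_{\mathcal A_j},$$
$$\|u\|_{X,j}=k^{1/2}\sum_{i\le N+1}\|r^{i-1}\nabla^in\|_{Q\cap\mathcal A_j}+\|\nabla v\|_{Y,j}+\|v/\rho\|_{Y,j}.$$
The Banach spaces $Y=Y^N$ and $X=X^N$ are defined by taking suprema over $j\ge0$.

For fixed $k$ these are the usual uniformly local weighted Sobolev spaces, with $N$ and $N+1$ derivatives. By Lemma 4.1(1),
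$$\|E_A\|_Y\lesssim1,\qquad \|F_A\|_Y\lesssim k^{1/2}.\tag{5.6}$$

Below, $\sum'_i$ denotes a sum over those $i$ within a fixed distance of $j$.

**Lemma 5.4.** *For invariant $u$ we have $\|u\|_{X,j}\lesssim\sum'_i\big(\|\mathcal Lu\|_{Y,i}+\|u/r\|_{\mathcal A_i}\big)$.*

*Proof.* For fixed $k$ the derivatives in question exist by elliptic regularity, since $Ku$ is as regular as $u$. Cut-off functions of $r$ commute with $D_A$ up to $O(1/r)$, so Proposition 5.1 may be applied locally.

Differentiating the coefficients in (4.1) shows that, on $U_1$, the commutator $[T_i,D_A]u$ is a combination with bounded coefficients of
$$\lambda^{-1}D_{\mathbb A}\hat u,\qquad \partial\hat u,\qquad (\rho/r)\nabla u,\qquad u/r .$$
Outside $U_1$ the last two terms suffice. So the norm of the commutator is bounded by $[u]$, and iterated commutators have the same form.

Also $\|T^IKu\|\lesssim\sum_{|J|\le|I|}\|T^Ju/r\|$, and $\|T_iu/r\|\lesssim[u]$. Applying (5.1) to $T^Iu$, we bound $[T^Iu]$ for $|I|\le N$ by induction on $|I|$.

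The projection $\pi$ commutes with the $T_i$. As in the proof of (5.2), we therefore bound the $n$-part of the norm, together with $\nabla T^Iv$ and $T^Iv/\rho$.

It remains to include the derivatives $\rho\nabla$. We have $D_Av=\mathcal Lu-\mathcal LZ(n)$, and the right side is now bounded in $Y$, by (4.7) and its derivatives. By Lemma 4.1(1), the connection $A$ has uniformly bounded geometry on balls of radius comparable to $\rho$. Apply the interior estimates for $D_A$ on these balls to $T^Iv$. The commutator terms involve only $\nabla T^Jv$ and $T^Jv/r$ with $|J|<|I|$, so a second induction completes the proof. ∎

**Theorem 5.5.** *For large $k$, the operator $\mathcal L\colon X\to Y$ has a right inverse $G$ whose norm is bounded independently of $k$.*

*Proof.* Let $E_j$ be the restriction of $E\in Y$ to $\mathcal A_j$. Solve $\mathcal Lu_j=E_j$ by Proposition 5.2(1), with the weight $\varpi=(r/2^j+2^j/r)^{\mu_0}$. Then
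$$\|u_j/r\|_{\mathcal A_i}\lesssim2^{-\mu_0|i-j|}\|E\|_Y .$$
So $GE=\sum_ju_j$ converges locally, and Lemma 5.4 bounds it in $X$. ∎

## 6 Construction of the Instantons

### 6.1 The Non-Linear Equation

Let $u=Z(n)+v\in X$ and write $v=(f,a)$. Put $\Psi=\mathrm{id}+\tilde n$ and $\psi_n=\Psi^*\psi$. The form $\psi_n$ is closed, and it is a polynomial in $\nabla\tilde n$ with linear part $L_{\tilde n}\psi$.

Let $\mathcal G(u)$ be the spinor whose 0-form part is that of $D_Au$, and whose 1-form part is
$$*(\psi_n\wedge F_{A+a})+d_{A+a}f .$$
By (4.6) we have $\mathcal G(u)=E_A+\mathcal Lu+\mathcal N(u)$, where
$$\begin{aligned}\mathcal N(u)={}&*\big((\psi_n-\psi-L_{\tilde n}\psi)\wedge F_A\big)+*\big((\psi_n-\psi)\wedge d_Aa\big)\\&+\tfrac12*(\psi_n\wedge[a\wedge a])+[a,f]-\nabla\tilde n\star E_A .\end{aligned}$$

**Lemma 6.1.** *On any fixed ball in $X$ we have $\|\mathcal N(u)-\mathcal N(u')\|_{Y,j}\lesssim\varepsilon^{1/2}\sum'_i\|u-u'\|_{X,i}$.*

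*Proof.* In $U_1$, apply the Sobolev embedding theorem on the shells $\rho\asymp\rho_0$, in the six variables $q/r$ and $x/\rho_0$. Outside $U_1$, apply it on balls of radius comparable to $r$. This gives
$$|E|_{N-4}\lesssim\rho^{-3/2}r^{-1/2}\|E\|_Y .\tag{6.1}$$
Since $N\ge8$, the Leibniz rule yields $\|\rho^{3/2}r^{1/2}E\otimes E'\|_Y\lesssim\|E\|_Y\|E'\|_Y$.

The bracket of two multiples of $\Theta$ vanishes. So every term of a bracket $[v,v']$ contains a factor $v^\perp$ or $v'^\perp$. By Lemma 4.1(3), each such term is $\varepsilon r\rho$ times a product of two elements of $Y$. Since $\varepsilon r\rho\lesssim\varepsilon^{1/2}\rho^{3/2}r^{1/2}$, we obtain
$$\|[v,v']\|_Y\lesssim\varepsilon^{1/2}\|u\|_X\|u'\|_X .$$

We also have
$$\|\nabla\tilde n\otimes E\|_Y\lesssim\varepsilon^{1/2}\|u\|_X\|E\|_Y .$$
Indeed, if at most $N-2$ derivatives fall on $\nabla\tilde n$, then that factor is bounded pointwise by the Sobolev embedding on $Q$. Otherwise at most one derivative falls on $E$. In that case two further derivatives in $q$ bound the $L^2$-norm of this factor on each fibre.

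The first term of $\mathcal N$ contains at least two factors $\nabla\tilde n$, and $\|F_A\|_Y\lesssim\varepsilon^{-1/2}$. Each other term contains either a bracket, or a factor $\nabla\tilde n$ multiplying a bounded element of $Y$. All the terms are polynomial and all the estimates are local, so the lemma follows. ∎

**Proposition 6.2.** *For large $k$ there is $u\in X^9$ with $\mathcal G(u)=0$ and $\|u\|_X\lesssim1$. The map $\Psi$ is a diffeomorphism, and*
$$A_k=(\Psi^{-1})^*(A+a)$$
*is gauge equivalent to a smooth $G_2$-instanton. For fixed $k$ it satisfies $|F_{A_k}|=O(r^{-2})$.*

*Proof.* By (5.6), Theorem 5.5 and Lemma 6.1, the map $u\mapsto-G(E_A+\mathcal N(u))$ is a contraction of a ball in $X^9$ whose radius is independent of $k$. Its fixed point solves $\mathcal G(u)=0$.

By Sobolev embedding, $n$ and $v$ are of class $C^5$ at least, and $|\nabla\tilde n|\lesssim\varepsilon^{1/2}$. So $\Psi$ is a diffeomorphism of $\mathbb R^7$.

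Since $\psi_n$ is closed, the Bianchi identity applied to the 1-form part of $\mathcal G(u)=0$ gives $d_{A+a}^*d_{A+a}f=0$. Thus $|f|^2$ is subharmonic. It tends to zero at infinity by (6.1), and so $f=0$.

Therefore $\Psi^*\psi\wedge F_{A+a}=0$, which says that $A_k$ is a $G_2$-instanton. It is smooth in local Coulomb gauges. The curvature bound follows from (6.1) and $\rho\gtrsim\varepsilon r$. ∎

### 6.2 Convergence at Infinity

**Proposition 6.3.** *For fixed large $k$, the instanton $A_k$ satisfies $e(2t)-e(t)=O(t^{-\mu_0})$.*

*Proof.* In this proof the constants in $O(\cdot)$ may depend on $k$, while those in $\lesssim$ may not. We work with $N=8$.

The bundle, the connection $A$ and the tube coordinates were built from $Q$ and $r$ by operations that commute with dilations. Using $C$ and $|p|$ instead gives dilation-invariant objects. By Lemma 3.1, the original objects converge to these with relative error $O(r^{-2})$, together with all derivatives.

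Hence, over the end, the dilation $S(p)=2p$ has a $\Gamma$-equivariant lift to the bundle which preserves all these objects up to such an error. To obtain it, patch the obvious lifts in the two trivialisations, average over $\Gamma$, and project to $\mathrm{SO}(3)$.

Put $(S^*u)(p)=2u(2p)$. Comparing the two sets of tube coordinates costs one derivative, which is available since $u\in X^9$. Therefore, for large $j$,
$$\|S^*u\|_{X,j}\lesssim1,\qquad \|\mathcal G(S^*u)\|_{Y,j}=O(2^{-j}).$$

Let $\eta$ be a cut-off function of $r$, which rises from $0$ to $1$ across a sufficiently distant region $\mathcal A_{j_0}$. Put $w=\eta(S^*u-u)$. By Lemma 5.4, multiplication by $\eta$ is uniformly bounded on $X$, so $\|u+w\|_X\lesssim1$. Since $\mathcal G(u)=0$,
$$\mathcal Lw=\mathcal G(u+w)-\big(\mathcal N(u+w)-\mathcal N(u)\big).$$

For large $t$ take $\varpi=(r^{-1}+r/t^2)^{-\mu_0}$, and write $\varpi_j=\varpi(2^j)$. This weight decays at infinity. So the sums below are finite, and Proposition 5.2(2) applies to $w$ by approximation. With Lemmas 5.4 and 6.1 it gives
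$$\sum_j\varpi_j^2\|w\|_{X,j}^2\lesssim\sum_j\varpi_j^2\|\mathcal G(u+w)\|_{Y,j}^2+\varepsilon\sum_j\varpi_j^2\|w\|_{X,j}^2 .$$
The last term can be absorbed. Since $\varpi\le r^{\mu_0}$ and $\mu_0<1$, the first sum on the right is bounded independently of $t$. Letting $t\to\infty$, we find $\|w\|_{X,j}=O(2^{-\mu_0j})$.

By Sobolev embedding, $\Psi$ commutes with $S$, and $A+a$ is preserved by $S$, up to relative errors $O(r^{-\mu_0})$ in $C^1$. Since $|\nabla F_{A_k}|=O(r^{-3})$, it follows that
$$16|F_{A_k}|^2(2p)-|F_{A_k}|^2(p)=O(r^{-4-\mu_0}).$$
Integrating over $B_t$ proves the proposition. ∎

We can now prove the main result.

**Theorem 6.4.** *For every sufficiently large even integer $k$ there is a smooth $G_2$-instanton $A_k$ on the trivial $\mathrm{SU}(2)$-bundle over $\mathbb R^7$ with the following properties.*

1. *$A_k$ is asymptotically conical with some rate $\mu<0$. Its limit $A_{k,\infty}$ is a smooth nearly Kähler instanton on the trivial $\mathrm{SU}(2)$-bundle over $S^6$.*
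2. *$\displaystyle\int_{S^6}|F_{A_{k,\infty}}|^2=\frac{32\pi^4}{\sqrt3}\,k+O(k^{1/2})$.*
3. *Both $A_k$ and $A_{k,\infty}$ have holonomy $\mathrm{SU}(2)$.*

*Proof.* Lift the connection of Proposition 6.2 to $\mathrm{SU}(2)$. Part (1) follows from Proposition 6.3 and Lemma 2.2.

By (4.2), and since $\theta$ ranges over an interval of length $\pi$, we have for large $t$
$$\int_{B_t}|F_A|^2=8\pi^2k\operatorname{Vol}(Q\cap B_t)+O(t^3\log k).$$
On each $\mathcal A_j$ the norm of $F_{A+a}-F_A$ is $O(1)$, while that of $F_A$ is $O(k^{1/2})$. The map $\Psi$ changes the metric and the radius by factors $1+O(k^{-1/2})$. So, uniformly for large $t$,
$$e(t)=8\pi^2k\,t^{-3}\operatorname{Vol}(Q\cap B_t)+O(k^{1/2}).$$
As $t^{-3}\operatorname{Vol}(Q\cap B_t)\to\frac13\operatorname{Area}(\Sigma)$, Lemma 2.2 gives (2).

The holonomy groups are connected, so each is either $\mathrm{SU}(2)$ or abelian. If the holonomy of $A_{k,\infty}$ were abelian, its curvature would be a harmonic 2-form on $S^6$ and would vanish, contradicting (2). If the holonomy of $A_k$ were abelian, then a parallel unit section of the adjoint bundle would pass to the limit, and the holonomy of $A_{k,\infty}$ would be abelian too. ∎

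**Remark 6.5.** The energy of $A_k$ concentrates along the four-manifold $M$ as $k\to\infty$. This is consistent with Tian's theory, in which concentration occurs in codimension four, because the energies here are unbounded. One may picture $A_k$ as $k/2$ instantons transverse to $Q$, spread evenly around the circle of associatives.

## 7 An Application to Singularities

We first record the consequence for gauge theory on the six-sphere.

**Corollary 7.1.** *The trivial $\mathrm{SU}(2)$-bundle over the nearly Kähler $S^6$ carries infinitely many irreducible instantons, no two of which are joined by a smooth path of instantons, even after a gauge transformation. None of them is $G_2$-invariant.*

*Proof.* Nearly Kähler instantons are Yang–Mills, so the energy is constant along smooth paths of them. By Theorem 6.4 it takes infinitely many values.

Every homomorphism $\mathrm{SU}(3)\to\mathrm{SU}(2)$ is trivial, and $S^6$ has no non-zero $G_2$-invariant 1-form. So every $G_2$-invariant $\mathrm{SU}(2)$-connection is flat. ∎

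Each of these connections is a singularity model which is attained by smooth solutions.

**Theorem 7.2.** *For each large even $k$, the cone over $A_{k,\infty}$ is a $G_2$-instanton on $\mathbb R^7\setminus\{0\}$ with structure group $\mathrm{SU}(2)$ and a non-removable isolated singularity at the origin. It is the limit of a family of smooth irreducible $G_2$-instantons on $\mathbb R^7$. The convergence is smooth away from the origin, up to gauge, and no energy is lost. The densities of these singularities are unbounded as $k\to\infty$.*

*Proof.* For the cone, $t^{-3}\int_{B_t}|F|^2$ equals the positive constant $\frac13\int_{S^6}|F_{A_{k,\infty}}|^2$. For a connection that extends smoothly over the origin, this quantity tends to zero with $t$. So the singularity is not removable, and Theorem 6.4(2) shows that the densities are unbounded.

The pullbacks of $A_k$ by $p\mapsto p/t$ are smooth $G_2$-instantons. By Definition 2.1 they converge smoothly to the cone away from the origin as $t\to0$. Their energy densities are bounded by $C_k|p|^{-4}$, which is locally integrable. By dominated convergence the energy densities converge in $L^1_{\rm loc}$. ∎

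**Remark 7.3.** Thus no local argument can exclude isolated conical singularities from the compactification of the $\mathrm{SU}(2)$ moduli space, or reduce them to a finite list of models without an energy bound. We have not shown that these singularities occur on a compact $G_2$-manifold.

## References

[1] M.F. Atiyah. Magnetic monopoles in hyperbolic spaces. In *Vector Bundles on Algebraic Varieties (Bombay, 1984)*, Oxford University Press, 1987.

[2] M.F. Atiyah and N.J. Hitchin. *The Geometry and Dynamics of Magnetic Monopoles*. Princeton University Press, 1988.

[3] M. Badran. Nonabelian Higgs fields from minimal submanifolds. arXiv:2610.35837, 2026.

[4] B. Charbonneau and D. Harland. Deformations of nearly Kähler instantons. *Comm. Math. Phys.*, 348:959–990, 2016.

[5] S.K. Donaldson and E. Segal. Gauge theory in higher dimensions, II. arXiv:0902.3239, 2009.

[6] S.K. Donaldson and R.P. Thomas. Gauge theory in higher dimensions. In *The Geometric Universe*, Oxford University Press, 1998.

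[7] J. Driscoll. Deformations of asymptotically conical $G_2$-instantons. arXiv:1911.01991, 2019.

[8] L. Foscolo and C. Ross. Calorons and constituent monopoles. arXiv:2207.08705, 2022.

[9] M. Günaydin and H. Nicolai. Seven-dimensional octonionic Yang–Mills instanton and its extension to an heterotic string soliton. *Phys. Lett. B*, 351:169–172, 1995.

[10] D. Gutwein and Y. Wang. The moduli space of conically singular instantons over an SU(3)-manifold. arXiv:2604.06057, 2026.

[11] D. Harland, T.A. Ivanova, O. Lechtenfeld and A.D. Popov. Yang–Mills flows on nearly Kähler manifolds and $G_2$-instantons. *Comm. Math. Phys.*, 300:185–204, 2010.

[12] R. Harvey and H.B. Lawson. Calibrated geometries. *Acta Math.*, 148:47–157, 1982.

[13] Y. Li. The large mass limit of $G_2$ and Calabi–Yau monopoles. arXiv:2503.12075, 2025.

[14] R.B. Lockhart and R.C. McOwen. Elliptic differential operators on noncompact manifolds. *Ann. Scuola Norm. Sup. Pisa Cl. Sci.*, 12:409–447, 1985.

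[15] J.D. Lotay and G. Oliveira. $G_2$-instantons on noncompact $G_2$-manifolds: results and open problems. arXiv:1812.11867.

[16] R.C. McLean. Deformations of calibrated submanifolds. *Comm. Anal. Geom.*, 6:705–747, 1998.

[17] M.K. Prasad and C.M. Sommerfield. Exact classical solution for the 't Hooft monopole and the Julia–Zee dyon. *Phys. Rev. Lett.*, 35:760–762, 1975.

[18] P. Price. A monotonicity formula for Yang–Mills fields. *Manuscripta Math.*, 43:131–166, 1983.

[19] C.H. Taubes. Stability in Yang–Mills theories. *Comm. Math. Phys.*, 91:235–263, 1983.

[20] G. Tian. Gauge theory and calibrated geometry, I. *Ann. of Math.*, 151:193–268, 2000.

[21] K. Uhlenbeck. Connections with $L^p$ bounds on curvature. *Comm. Math. Phys.*, 83:31–42, 1982.

[22] T. Walpuski. $G_2$-instantons, associative submanifolds and Fueter sections. arXiv:1205.5350.

[23] Y. Wang. Deformation of singular connections I: $G_2$-instantons with point singularities. Preprint, 2016.

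[24] F. Xu. On instantons on nearly Kähler 6-manifolds. *Asian J. Math.*, 13:535–568, 2009.
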